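\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{question}{Question}

\begin{document}
\title[The $p$-rank stratification of hypersurfaces]{Frobenius splittings and the $p$-rank stratification\\ of plane curves and hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general hypersurface in characteristic $p$ has an invertible Hasse--Witt matrix. We show that every smaller stable rank is also attained by a smooth hypersurface, in every degree, dimension, and characteristic, and that each of the resulting strata has the expected codimension. In particular, there are smooth plane curves of any degree with any $p$-rank between zero and the genus. The proof rests on a property of the anticanonical Frobenius splittings of the ambient variety, which we also verify for flag varieties and general Fano complete intersections. The same method produces curves of any $p$-rank with a given two-generated Weierstrass semigroup, or with given gonality and any sufficiently large genus.
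\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a smooth projective variety over an algebraically closed field $K$ of characteristic $p>0$. Frobenius acts on $H^{\dim Y}(Y,\cO_Y)$, a vector space whose dimension is the geometric genus $g$ of $Y$. The matrix of this action is the \emph{Hasse--Witt matrix}, and the rank of a high iterate of the action is the \emph{$p$-rank} of $Y$. It is an integer between $0$ and $g$. A curve has $p$-rank $r$ precisely when its Jacobian has $p^r$ points killed by $p$. For a hypersurface over a finite field, the $p$-rank counts the eigenvalues of Frobenius on the middle cohomology that are $p$-adic units.

The $p$-rank stratifies the base of any family, and the stratum of $p$-rank $r$ has expected codimension $g-r$. The systematic study of these strata, for hypersurfaces, abelian varieties, and curves, goes back to Koblitz \cite{Koblitz}. All the strata are known to be nonempty of the expected codimension for principally polarized abelian varieties \cite{Koblitz, Norman-Oort}, for curves of genus $g$ by Faber and van der Geer \cite[Theorem 2.3]{Faber-vdG}, and for hyperelliptic curves by Glass--Pries \cite{Glass-Pries} and Pries--Zhu \cite{Pries-Zhu}; see \cite{Pries} for a survey. This paper treats the case of hypersurfaces:

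\begin{question}
Fix $n\geq 2$ and $d\geq n+1$, and let $g=\binom{d-1}{n}$ be the geometric genus of a smooth hypersurface of degree $d$ in $\PP^n$. Let $0\leq r\leq g$.
\begin{enumerate}
\item Is there a smooth hypersurface of degree $d$ in $\PP^n$ with $p$-rank $r$?
\item Do these hypersurfaces form a locus of pure codimension $g-r$?
\end{enumerate}
\end{question}

The open stratum is well understood. A general hypersurface has $p$-rank $g$ by Koblitz \cite{Koblitz} and Miller \cite{Miller}; Illusie proved that it is even ordinary \cite{Illusie}, and Adolphson and Sperber gave a direct proof of generic invertibility using the coefficients of the monomials divisible by $x_0\cdots x_n$ \cite{Adolphson-Sperber}. At the other end one has special examples, such as the Fermat hypersurfaces whose degree divides some $p^e+1$ \cite{Shioda-Katsura}. Plane cubics are classical, and plane quartics are covered by the results on curves quoted above. As far as we know, even the existence of a smooth plane curve of $p$-rank zero was open for arbitrary $p$ and $d$.

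We answer both parts in the \emph{affirmative} (Theorem \ref{thm:hypersurfaces}):

\begin{thm*}
For all $p$, $n$, $d$, and $r$ as above, the smooth hypersurfaces of degree $d$ in $\PP^n$ with $p$-rank $r$ form a nonempty locally closed subset of $|\cO_{\PP^n}(d)|$ of pure codimension $g-r$.
\end{thm*}

For the moduli space of curves, one argues by induction on the genus, using curves of compact type in the boundary. Plane curves do not lend themselves to this: the components of a reducible nodal plane curve meet in many points, and the resulting cycles contribute to the $p$-rank. There is also little room, since $p$-rank zero imposes $g$ conditions on a linear system of dimension only $g+3d-1$.

Our approach puts the reducible members to use. If $s$ is an anticanonical section whose $(p-1)$-st power splits the ambient variety, such as $x_0\cdots x_n$ on $\PP^n$, then \emph{no} nonzero multiple of $s$ has $p$-rank zero (Lemma \ref{lem:key}). These multiples form a vector space of dimension exactly $g$. Hence the $p$-rank zero locus has codimension at least $g$, and purity then determines the dimension of every stratum. To see that no component of a stratum consists of singular hypersurfaces, we repeat the argument among the hypersurfaces singular at a given point, with a section $s$ that is itself singular there. We call the existence of enough such sections the property $\mathbf{S}$ (Definition \ref{defn:S}), and prove the theorem in this generality (Theorem \ref{thm:main}). The method has the following further applications.

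\subsection*{(1)}
The theorem holds for every ample linear system on a flag variety $G/P$ of dimension at least two (Theorem \ref{thm:flag}). In projective space, one may also prescribe a smooth hyperplane section (Theorem \ref{thm:section}).

\subsection*{(2)}
Every $p$-rank occurs among the smooth curves with a given down-closed Newton polygon (Theorem \ref{thm:polygon}). It follows that every $p$-rank occurs for pointed curves with Weierstrass semigroup $\langle a,b\rangle$ (Corollary \ref{cor:semigroup}), and for curves of gonality $k\geq 3$ and any genus $g\geq (k-2)(2k-3)$ (Corollary \ref{cor:gonality}). For arbitrary polygons the statement is \emph{false} (Example \ref{exa:triangle}).

\subsection*{(3)}
A general Fano complete intersection has $\mathbf{S}$ (Theorem \ref{thm:CI}). Thus every $p$-rank occurs for smooth positive-dimensional complete intersections in $\PP^N$, provided that the degrees, with the largest one omitted, add up to at most $N$ (Corollary \ref{cor:CI}).

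\section{Background}

Throughout, $K$ is an algebraically closed field of characteristic $p>0$, points are closed points, and $X$ is a smooth irreducible projective variety over $K$ of dimension $n\geq 2$.

\subsection{Stable rank and purity}

An additive endomorphism $\theta$ of a $g$-dimensional $K$-vector space $M$ is \emph{$p$-linear} if $\theta(\lambda v)=\lambda^p\theta(v)$ for $\lambda\in K$ and $v\in M$. Its \emph{stable rank} is $\dim_K\theta^g(M)$; this is zero exactly when $\theta$ is nilpotent. The vectors fixed by $\theta$ form an $\FF_p$-vector space whose dimension is the stable rank \cite[\S 14]{Mumford}.

Let $A$ be a $g\times g$ matrix of regular functions on a variety $Z$. For $z\in Z$, write $\rho(z)$ for the stable rank of $v\mapsto A(z)v^{(p)}$, where $(-)^{(p)}$ raises each entry to the $p$-th power. Since $\rho(z)$ is the rank of $AA^{(p)}\cdots A^{(p^{g-1})}$ at $z$, the sets $\{\rho\leq r\}$ are closed.

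We need the following form of purity. It is due to Zink \cite[Proposition 5]{Zink}, and the affineness behind it to Deligne, Vasiu, and Li; see \cite{Li-Vasiu}. We recall the argument by Artin--Schreier equations.

\begin{lem}\label{lem:purity}
Let $Z$ be an irreducible affine variety, and let $r$ be the maximum of $\rho$ on $Z$. Then $\{z\in Z \mid \rho(z)<r\}$ is empty or of pure codimension one in $Z$.
\end{lem}

\begin{proof}
We may assume that $r>0$. Let $Z^\circ$ be the open set where $\rho=r$. The equations $A(z)v^{(p)}=v$ define an affine group scheme $\Sigma\subseteq Z\times\Aff^g$, which is \'etale over $Z$ by the Jacobian criterion. Its zero section is therefore open and closed. Consequently, in the $r$-fold fibre power of $\Sigma$ over $Z$, the $\FF_p$-linearly independent tuples form an open and closed subscheme $\Sigma'$. Thus $\Sigma'$ is affine.

The map $\Sigma'\to Z$ is \'etale with image $Z^\circ$, and $\mathrm{GL}_r(\FF_p)$ acts simply transitively on each nonempty fibre. So $\Sigma'\to Z^\circ$ is a torsor under a finite group, and $Z^\circ$ is affine. The complement of a nonempty affine open subset of an irreducible variety is empty or of pure codimension one.
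\end{proof}

\subsection{The Hasse--Witt operator and Frobenius splittings}

\begin{defn}
Let $L$ be a line bundle on $X$ and $f\in H^0(X,L)$. The map $u\mapsto f^{p-1}u^p$ on local sections of $L^{-1}$ induces a $p$-linear map
\[\theta_f\colon H^n(X,L^{-1})\longrightarrow H^n(X,L^{-1}).\]
We write $\rho(f)$ for its stable rank, and set
\[g=\dim H^n(X,L^{-1})=\dim H^0(X,\omega_X\otimes L).\]
For a linear subspace $U\subseteq H^0(X,L)$, set $U_{\leq r}=\{f\in U\mid \rho(f)\leq r\}$.
\end{defn}

In a fixed basis, the entries of the matrix of $\theta_f$ are forms of degree $p-1$ in $f$. Hence $U_{\leq r}$ is a closed cone, and $\rho(0)=0$.

\begin{lem}\label{lem:HW}
Assume that $H^{n-1}(X,\cO_X)=H^n(X,\cO_X)=0$. If $Y$ is the divisor of a nonzero section $f\in H^0(X,L)$, then $H^{n-1}(Y,\cO_Y)$ has dimension $g$, and Frobenius acts on it with stable rank $\rho(f)$.
\end{lem}

\begin{proof}
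The exact sequence
\[0\longrightarrow L^{-1}\stackrel{f}{\longrightarrow}\cO_X\longrightarrow\cO_Y\longrightarrow 0\]
gives $H^{n-1}(Y,\cO_Y)\cong H^n(X,L^{-1})$. This isomorphism carries Frobenius to $\theta_f$, because $(fu)^p=f\cdot f^{p-1}u^p$.
\end{proof}

\begin{defn}
A section $s\in H^0(X,\omega_X^{-1})$ is a \emph{splitting section} if $\theta_s$ is nonzero on the one-dimensional space $H^n(X,\omega_X)$.
\end{defn}

By Serre duality, this says that a scalar multiple of $s^{p-1}$ is a Frobenius splitting of $X$ in the sense of Mehta and Ramanathan \cite{Mehta-Ramanathan}. We use two standard criteria.

\begin{lem}\label{lem:criteria}\cite[Proposition 1.3.11, Theorem 1.4.10]{Brion-Kumar}
Let $D$ be the divisor of a nonzero section $s$ of $\omega_X^{-1}$. Then $s$ is a splitting section in each of the following cases.
\begin{enumerate}[\quad\rm(1)]
\item Near some point $x$, the divisor $D$ is a sum of $n$ smooth prime divisors meeting transversally at $x$.
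\item $D$ is reduced and is compatible with some Frobenius splitting of $X$.
\end{enumerate}
\end{lem}

For complete intersections there is an explicit test, essentially Fedder's criterion \cite{Fedder}. Verifying it by means of squarefree initial terms is a device of Knutson \cite{Knutson}; for the version with pairwise coprime initial terms, see also \cite[\S 3]{Pandey}.

\begin{lem}\label{lem:Fedder}
Let $\underline{f}=f_1,\ldots,f_c$ and $s$ be forms of positive degree in $K[x_0,\ldots,x_N]$ whose degrees add up to $N+1$. Let $\eta(\underline{f},s)$ be the coefficient of $(x_0\cdots x_N)^{p-1}$ in $(f_1\cdots f_c\,s)^{p-1}$.
\begin{enumerate}[\quad\rm(1)]
\item If $\underline{f}$ defines a smooth complete intersection $X$ of dimension at least two, then $s|_X$ is a splitting section if and only if $\eta(\underline{f},s)\neq 0$.
\item If, for some term order, the initial terms of $f_1,\ldots,f_c,s$ are squarefree and pairwise coprime, then $\eta(\underline{f},s)\neq 0$.
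\end{enumerate}
\end{lem}

\begin{proof}
By adjunction, $s|_X$ is a section of $\omega_X^{-1}$. The Koszul complex on $\underline{f}$ identifies $H^n(X,\omega_X)$ with $H^N(\PP^N,\cO(-N-1))$, and $\theta_s$ with $u\mapsto (f_1\cdots f_c\,s)^{p-1}u^p$. This map multiplies the generator $[1/(x_0\cdots x_N)]$ by $\eta(\underline{f},s)$, which proves (1). In (2), the initial monomial of $f_1\cdots f_c\,s$ is squarefree of degree $N+1$, so that of its $(p-1)$-st power is $(x_0\cdots x_N)^{p-1}$.
\end{proof}

\section{The property $\mathbf{S}$}

A section $f$ of a line bundle $L$ is \emph{singular} at a point $x$ if its germ lies in $\frakm_x^2L_x$.

\begin{defn}\label{defn:S}
The variety $X$ has the property $\mathbf{S}$ if the following conditions hold.
\begin{enumerate}[\quad\rm(a)]
\item For every point $x\in X$, some splitting section vanishes at $x$.
\item For every point $x$ in a dense open subset of $X$, some splitting section is singular at $x$.
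\end{enumerate}
\end{defn}

\begin{rmk}\label{rmk:homogeneous}
Automorphisms of $X$ carry splitting sections to splitting sections. So a homogeneous variety has $\mathbf{S}$ as soon as one splitting section is singular at one point.
\end{rmk}

For the rest of this section, fix a line bundle $L$ on $X$. Given a splitting section $s$, set
\[W_s=s\cdot H^0(X,\omega_X\otimes L)\subseteq H^0(X,L).\]
This subspace has dimension $g$. Everything that follows depends on the next observation.

\begin{lem}\label{lem:key}
If $s$ is a splitting section, then $\rho(f)>0$ for every nonzero $f\in W_s$.
\end{lem}

\begin{proof}
Write $f=sh$ with $0\neq h\in H^0(X,\omega_X\otimes L)$. By Serre duality, multiplication by $h$ is a nonzero, hence surjective, map
\[H^n(X,L^{-1})\longrightarrow H^n(X,\omega_X).\]
For a local section $u$ of $L^{-1}$, we have
\[h\cdot (sh)^{p-1}u^p=s^{p-1}(hu)^p.\]
Therefore $h\circ\theta_f^e=\theta_s^e\circ h$ for each $e>0$. Since $\theta_s$ is bijective, the right side is nonzero, and so $\theta_f$ is not nilpotent.
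\end{proof}

Combining this with purity bounds the strata from both sides. It will be important that the subspace $U$ below need not contain $W_s$.

\begin{lem}\label{lem:bounds}
Let $U\subseteq H^0(X,L)$ be a linear subspace, and let $0\leq r\leq g$.
\begin{enumerate}[\quad\rm(1)]
\item Every irreducible component of $U_{\leq r}$ has dimension at least $\dim U-g+r$.
\item Let $Z\subseteq U$ be an irreducible closed cone on which the maximum of $\rho$ is $r>0$. Then $Z\cap U_{\leq r-1}$ contains an irreducible closed cone of dimension $\dim Z-1$.
\item For every splitting section $s$, we have
\[\dim U_{\leq r}\leq \dim(U+W_s)-g+r.\]
\end{enumerate}
\end{lem}

\begin{proof}
We prove (1) by descending induction on $r$, starting from $U_{\leq g}=U$. Let $r<g$, let $Z$ be a component of $U_{\leq r}$, and choose a component $Z'$ of $U_{\leq r+1}$ containing it. If $Z\neq Z'$, then the maximum of $\rho$ on $Z'$ is $r+1$, and $Z$ is a component of the locus in $Z'$ where $\rho<r+1$. By Lemma \ref{lem:purity}, we have $\dim Z\geq\dim Z'-1$ in either case.

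In (2), the cone $Z\cap U_{\leq r-1}$ contains the origin, so it has pure codimension one in $Z$ by Lemma \ref{lem:purity}. Its components are again cones.

For (3), let $Z$ be a component of $U_{\leq r}$. Applying (2) at most $r$ times, we reach an irreducible closed cone $Z_0\subseteq U_{\leq 0}$ with $\dim Z_0\geq\dim Z-r$. By Lemma \ref{lem:key}, the cone $Z_0$ meets the linear subspace $U\cap W_s$ of $U$ exactly at the origin. Hence
\[\dim Z-r\leq\dim Z_0\leq\dim U-\dim(U\cap W_s)=\dim(U+W_s)-g.\qedhere\]
\end{proof}

\begin{prop}\label{prop:dimension}
Suppose that $U\subseteq H^0(X,L)$ contains $W_s$ for some splitting section $s$. Let $0\leq r\leq g$, and let $Z$ be an irreducible component of $U_{\leq r}$.
\begin{enumerate}[\quad\rm(1)]
\item $Z$ has codimension $g-r$ in $U$, and a general $f\in Z$ has $\rho(f)=r$.
\item If $r>0$, then $Z$ contains an irreducible component of $U_{\leq r-1}$.
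\item The projection $Z\to U/W_s$ is surjective. It is finite if $r=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $U+W_s=U$, the two bounds of Lemma \ref{lem:bounds} agree, for every $r$. In particular, $Z$ is too large to lie in $U_{\leq r-1}$. This proves (1), and (2) now follows from Lemma \ref{lem:bounds}(2) by comparing dimensions.

By (2), it suffices to prove (3) when $r=0$. In that case $Z$ is a cone with $Z\cap W_s=\{0\}$, so its projection to $U/W_s$ is finite. As $\dim Z=\dim U/W_s$, the projection is surjective.
\end{proof}

So far we have allowed singular divisors. The next lemma removes them. For $x\in X$, let $U^x$ denote the subspace of sections in $U$ that are singular at $x$.

\begin{lem}\label{lem:smooth}
Let $U\subseteq H^0(X,L)$ be a linear subspace and $T\subseteq X$ a locally closed subset. Suppose that for each $x\in T$ there is a splitting section $s$, depending on $x$, with
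\[\dim(U^x+W_s)+\dim T<\dim U.\]
Then, for $0\leq r\leq g$, a general element of each irreducible component of $U_{\leq r}$ is singular at no point of $T$.
\end{lem}

\begin{proof}
Consider the closed subset
\[\Gamma=\{(x,f)\in T\times U_{\leq r}\mid f\text{ is singular at }x\}\]
of $T\times U$. Its fibre over $x\in T$ is $(U^x)_{\leq r}$. By Lemma \ref{lem:bounds}(3) applied to $U^x$, this fibre has dimension less than $\dim U-\dim T-g+r$. Thus
\[\dim\Gamma<\dim U-g+r.\]
By Lemma \ref{lem:bounds}(1), the closure of the image of $\Gamma$ in $U$ contains no component of $U_{\leq r}$.
\end{proof}

\begin{thm}\label{thm:main}
Suppose that $X$ has $\mathbf{S}$ and that $H^{n-1}(X,\cO_X)=0$. Let $L$ be very ample. Then the smooth members of $|L|$ have geometric genus $g=h^0(X,\omega_X\otimes L)$. For $0\leq r\leq g$, let $|L|_r$ be the locally closed set of smooth members of $p$-rank $r$.
\begin{enumerate}[\quad\rm(1)]
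\item $|L|_r$ is nonempty and has pure codimension $g-r$ in $|L|$.
\item If $r<g$, then $|L|_r$ lies in the closure of $|L|_{r+1}$.
\item If $r>0$, then the closure of each irreducible component of $|L|_r$ contains an irreducible component of $|L|_{r-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
By condition (a), $\omega_X^{-1}$ is the line bundle of a nonzero effective divisor. Hence $H^0(X,\omega_X)=0$, and so $H^n(X,\cO_X)=0$. By Lemma \ref{lem:HW}, a smooth divisor with equation $f\in U=H^0(X,L)$ has geometric genus $g$ and $p$-rank $\rho(f)$.

Since $L$ is very ample, for every $x\in X$ we have
\[U/U^x\cong L_x/\frakm_x^2L_x,\]
a space of dimension $n+1$. Let $X^\circ$ be the dense open set of condition (b). For $x\in X^\circ$, choose a splitting section $s$ that is singular at $x$. Then $W_s\subseteq U^x$, so
\[\dim(U^x+W_s)=\dim U-n-1.\]
Thus Lemma \ref{lem:smooth} applies to $T=X^\circ$. For $x\notin X^\circ$, choose a splitting section $s$ that vanishes at $x$. The class of $sh$ in $U/U^x$ then depends only on the value of $h$ at $x$. So the image of $W_s$ in $U/U^x$ has dimension at most one, and
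\[\dim(U^x+W_s)\leq\dim U-n.\]
As $X\smallsetminus X^\circ$ has dimension at most $n-1$, Lemma \ref{lem:smooth} applies to this set as well.

It follows that a general element of each component of $U_{\leq r}$ is singular at no point of $X$. Such an element is nonzero and defines a smooth divisor, which has $p$-rank $r$ by Proposition \ref{prop:dimension}(1). Therefore the affine cone over $|L|_r$ is a dense open subset of $U_{\leq r}$. The latter set is nonempty because it contains $0$. Now (2) follows from $U_{\leq r}\subseteq U_{\leq r+1}$, and (1) and (3) from Proposition \ref{prop:dimension}.
\end{proof}

\section{Consequences of the property $\mathbf{S}$}

\subsection{Plane curves and hypersurfaces}

We can now answer the question of the introduction.

\begin{thm}\label{thm:hypersurfaces}
Let $n\geq 2$ and $d\geq 1$, and set $g=\binom{d-1}{n}$. For each $0\leq r\leq g$, the smooth hypersurfaces of degree $d$ in $\PP^n$ with $p$-rank $r$ form a nonempty locally closed subset of $|\cO_{\PP^n}(d)|$ of pure codimension $g-r$.
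\end{thm}

\begin{proof}
The section $x_0\cdots x_n$ of $\omega_{\PP^n}^{-1}$ is a splitting section by Lemma \ref{lem:criteria}(1), and it is singular at $[1:0:\cdots:0]$ since $n\geq 2$. So $\PP^n$ has $\mathbf{S}$ by Remark \ref{rmk:homogeneous}, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{rmk}
Proposition \ref{prop:dimension}(3) makes the case $r=0$ more precise. Assign arbitrary coefficients to the monomials of degree $d$ that are not divisible by $x_0\cdots x_n$. Then there is a finite, nonzero number of ways to choose the other $g$ coefficients so that the Hasse--Witt operator is nilpotent. If the assigned coefficients are general, all of the resulting hypersurfaces are smooth.

Taking $K=\overline{\FF}_p$ and applying Fulton's trace formula \cite{Fulton}, we obtain for all $p$, $n\geq 2$, and $d$ a smooth hypersurface $Y\subseteq\PP^n$ of degree $d$ over some finite field $\FF_q$ of characteristic $p$ such that
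\[\#Y(\FF_{q^e})\equiv 1 \pmod p\quad\text{for all } e>0.\]
This is the congruence that the Chevalley--Warning theorem gives when $d\leq n$.
\end{rmk}

A smooth hyperplane section places no restriction on the $p$-rank:

\begin{thm}\label{thm:section}
Let $n,d\geq 2$, let $H\subseteq\PP^n$ be a hyperplane, and let $Y_0$ be a smooth hypersurface of degree $d$ in $H$. For each $0\leq r\leq\binom{d-1}{n}$, there is a smooth hypersurface $Y\subseteq\PP^n$ of degree $d$ and $p$-rank $r$ with $Y\cap H=Y_0$.
\end{thm}

\begin{proof}
Let $H$ be given by $x_n=0$, and $Y_0$ by a form $f_0\in K[x_0,\ldots,x_{n-1}]$. Set
\[U=Kf_0\oplus x_n\,K[x_0,\ldots,x_n]_{d-1}.\]
For $x\notin H$, choose a basis $\ell_1,\ldots,\ell_n$ of the linear forms vanishing at $x$. Then $s=x_n\ell_1\cdots\ell_n$ is a splitting section, and $W_s\subseteq U^x\subseteq U$. Since $d\geq 2$, the subspace $U^x$ has codimension $n+1$ in $U$. Hence Proposition \ref{prop:dimension} applies to $U$, and so does Lemma \ref{lem:smooth} with $T=\PP^n\smallsetminus H$.

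Let $f$ be a general element of a component of $U_{\leq r}$. Then $\rho(f)=r$, and $f$ is not singular outside $H$. The coefficient of $f_0$ is a nonzero linear function on $U/W_s$, so it does not vanish at $f$, by Proposition \ref{prop:dimension}(3). The hypersurface $Y$ defined by $f$ thus satisfies $Y\cap H=Y_0$ as schemes. Since $Y_0$ is smooth, $Y$ is also smooth along $H$.
\end{proof}

\subsection{Divisors on flag varieties}

\begin{thm}\label{thm:flag}
Let $G$ be a connected semisimple group and $P$ a reduced parabolic subgroup with $\dim G/P\geq 2$. Then $G/P$ has $\mathbf{S}$, and the conclusions of Theorem \ref{thm:main} hold for every ample line bundle on $G/P$.
\end{thm}

\begin{proof}
Knutson, Lam, and Speyer show that the reduced union $D$ of the projected Richardson varieties of codimension one in $G/P$ is an anticanonical divisor, and that it is compatibly Frobenius split \cite[\S 5]{KLS}. By Lemma \ref{lem:criteria}(2), it is the divisor of a splitting section. Now $D$ is connected, being an ample divisor on a variety of dimension at least two. It is reducible, since it contains both the Schubert divisors and the opposite Schubert divisors. So $D$ has a singular point, and $G/P$ has $\mathbf{S}$ by Remark \ref{rmk:homogeneous}. Finally, $\cO_{G/P}$ has no higher cohomology, and ample line bundles on $G/P$ are very ample \cite[Chapter 3]{Brion-Kumar}.
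\end{proof}

\subsection{Curves with a given Newton polygon}

Let $\Delta\subseteq\mathbb{R}^2$ be a two-dimensional convex lattice polygon. A Laurent polynomial $f(x,y)$ with Newton polygon $\Delta$ is \emph{nondegenerate} if it defines a smooth curve in the torus and the one-variable polynomial attached to each edge of $\Delta$ has simple roots. We call $\Delta$ \emph{down-closed} if it lies in the first quadrant and contains the rectangle $[0,a]\times[0,b]$ whenever it contains $(a,b)$. The line bundle attached to $\Delta$ on a smooth toric surface need not be ample, so here we use Proposition \ref{prop:dimension} and Lemma \ref{lem:smooth} directly.

\begin{thm}\label{thm:polygon}
Let $\Delta$ be down-closed with $g$ interior lattice points, and let $0\leq r\leq g$. There is a nondegenerate polynomial with Newton polygon $\Delta$ that defines a smooth irreducible curve in $\Aff^2$ whose smooth completion has genus $g$ and $p$-rank $r$.
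\end{thm}

\begin{proof}
The inner normals to the edges of $\Delta$ are $(1,0)$, $(0,1)$, and some vectors in the closed third quadrant. By subdividing only the third quadrant of the fan of $\PP^1\times\PP^1$, we obtain a smooth projective toric surface $X$ whose fan refines the normal fan of $\Delta$. It contains $\Aff^2$; let $D_\infty$ be the reduced complement. Let $L$ be the nef and big line bundle attached to $\Delta$. Then $U=H^0(X,L)$ is the space of polynomials supported in $\Delta$, and the interior lattice points give a basis of $H^0(X,\omega_X\otimes L)$.

For $(\alpha,\beta)\in\Aff^2$, consider the rational form
\[\frac{dx\wedge dy}{(x-\alpha)(y-\beta)}=\frac{x}{x-\alpha}\cdot\frac{y}{y-\beta}\cdot\frac{dx\wedge dy}{xy}.\]
Along each component of $D_\infty$, the function $x$ either has a pole or restricts to a nonconstant function, and likewise for $y$. So the first two factors on the right have order zero there. The form therefore has no zeros on $X$, and it has simple poles along $D_\infty$ and along the closures of the lines $x=\alpha$ and $y=\beta$. Its inverse $s_{\alpha,\beta}$ is a section of $\omega_X^{-1}$ that is singular at $(\alpha,\beta)$, and it is a splitting section by Lemma \ref{lem:criteria}(1). Since $1,x,y\in U$, the sections singular at $(\alpha,\beta)$ form a subspace of codimension three in $U$, and this subspace contains $W_{s_{\alpha,\beta}}$. Thus Lemma \ref{lem:smooth} applies with $T=\Aff^2$.

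Let $f$ be a general element of a component of $U_{\leq r}$, and let $C\subseteq X$ be its divisor. Then $\rho(f)=r$, and $C\cap\Aff^2$ is smooth. The space $W_{s_{0,0}}$ is spanned by the interior monomials of $\Delta$. By Proposition \ref{prop:dimension}(3), the coefficients of $f$ on the boundary of $\Delta$ are therefore general. In particular, the coefficients at the vertices are nonzero and the edge polynomials have simple roots. So $f$ is nondegenerate, and $C$ avoids the torus-fixed points and meets the toric boundary transversally. Hence $C$ is smooth. It is connected because $H^1(X,L^{-1})=0$, by Batyrev--Borisov vanishing \cite[Theorem 9.2.7]{CLS}. By Lemma \ref{lem:HW}, it has genus $g$ and $p$-rank $r$.
\end{proof}

\begin{cor}\label{cor:semigroup}
Let $a,b\geq 2$ be coprime, and let $0\leq r\leq (a-1)(b-1)/2$. There is a smooth projective curve of $p$-rank $r$ with a point whose Weierstrass semigroup is $\langle a,b\rangle$.
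\end{cor}

\begin{proof}
Apply Theorem \ref{thm:polygon} to the triangle with vertices $(0,0)$, $(b,0)$, $(0,a)$. The curve has genus $g=(a-1)(b-1)/2$. The hypotenuse has lattice length one and inner normal $(-a,-b)$, so there is a single point at infinity, where $x$ and $y$ have poles of orders $a$ and $b$. The Weierstrass semigroup at this point contains $\langle a,b\rangle$, and both semigroups have $g$ gaps.
\end{proof}

The case $a=2$ recovers the existence of hyperelliptic curves of every genus and $p$-rank \cite{Glass-Pries, Pries-Zhu}. We next pass to higher gonality.

\begin{cor}\label{cor:gonality}
Let $k\geq 3$, $g\geq (k-2)(2k-3)$, and $0\leq r\leq g$. There is a smooth projective curve of genus $g$, gonality $k$, and $p$-rank $r$.
\end{cor}

\begin{proof}
Write $g=(k-1)(m-1)-j$ with $0\leq j\leq k-2$. The bound on $g$ gives $m\geq 2k-3$. Let $\Delta$ be the convex hull of
\[(0,0),\quad (m,0),\quad (m,k-2),\quad (m-2j,k),\quad (0,k).\]
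This polygon is down-closed. It has $m-1$ interior lattice points at each height $1,\ldots,k-2$ and $m-j-1$ at height $k-1$, for a total of $g$. Let $f$ and $C$ be the polynomial and the projective curve of $p$-rank $r$ given by Theorem \ref{thm:polygon}. Since $f$ has degree $k$ in $y$, the function $x$ has degree $k$ on $C$.

Let $\omega$ be the residue of $dx\wedge dy/f$ along $C$; it has no zeros on $C\cap\Aff^2$. By adjunction, $x^uy^v\omega$ is regular on $C$ whenever $(u+1,v+1)$ is interior to $\Delta$. As $m\geq k$ and $m-j\geq 2$, this holds for all $u,v\geq 0$ with $u+v\leq k-2$.

Suppose that $C$ has a finite map to $\PP^1$ of degree $e<k$. Choose a fibre $E$ contained in $\Aff^2$. The polynomials of degree at most $e-1$ surject onto the coordinate ring of any subscheme of $\Aff^2$ of length $e$. Hence $H^0(C,\omega_C)\to H^0(E,\omega_C|_E)$ is surjective. Riemann--Roch now gives $h^0(C,\cO_C(E))=1$, a contradiction.
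\end{proof}

A single splitting section suffices for the dimension count in Proposition \ref{prop:dimension}. It does \emph{not} suffice for the existence of smooth members:

\begin{exa}\label{exa:triangle}
Let $p=3$, and let $\Delta$ be the triangle with vertices $(1,0)$, $(0,1)$, $(-1,-1)$, so that $g=1$. On a smooth toric surface attached to $\Delta$, the toric boundary is the divisor of a splitting section. A Laurent polynomial with Newton polygon $\Delta$ has the form
\[f=ax+by+\frac{c}{xy}+t,\qquad abc\neq 0.\]
The matrix of $\theta_f$ is the constant term of $f^2$, namely $t^2$. So the locus $\rho=0$ is $t=0$, of codimension one as predicted. But when $t=0$, the polynomial $f$ and both of its partial derivatives vanish at the point of the torus where $ax=by=c/(xy)$. Thus no nondegenerate curve with this Newton polygon has $p$-rank zero. For other unusual behaviour of curves on toric surfaces in positive characteristic, see \cite{CST, Tyomkin}.
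\end{exa}

\section{General Fano complete intersections have $\mathbf{S}$}

A complete intersection is rarely homogeneous, so Remark \ref{rmk:homogeneous} is not available. Instead, we let the equations vary and check the two conditions of $\mathbf{S}$ using equations with squarefree initial terms.

\begin{thm}\label{thm:CI}
Let $c\geq 1$ and $d_1,\ldots,d_c\geq 2$ satisfy $d_1+\cdots+d_c\leq N$ and $n=N-c\geq 2$. A general complete intersection of multidegree $(d_1,\ldots,d_c)$ in $\PP^N$ has $\mathbf{S}$.
\end{thm}

\begin{proof}
Let $R=K[x_0,\ldots,x_N]$, $m=d_1+\cdots+d_c$, and $\iota=N+1-m$. Set
\[A=R_{d_1}\times\cdots\times R_{d_c}\quad\text{and}\quad I=\{(\underline{f},x)\in A\times\PP^N\mid \underline{f}(x)=0\}.\]
The variety $I$ is a vector bundle over $\PP^N$, so it is irreducible. It is proper and surjective over $A$. Define squarefree monomials
\[\mu_1=x_0\cdots x_{d_1-1},\quad\ldots,\quad\mu_c=x_{m-d_c}\cdots x_{m-1},\quad \sigma=x_m\cdots x_{N-1}\]
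in consecutive blocks of variables, with $\deg\mu_i=d_i$, and with $\sigma=1$ if $m=N$. Thus $\mu_1\cdots\mu_c\,\sigma x_N=x_0\cdots x_N$. A general $\underline{f}\in A$ defines a smooth irreducible variety, on which splitting sections are detected by the function $\eta$ of Lemma \ref{lem:Fedder}.

We first verify condition (a). Let $I'\subseteq I$ be the set of pairs $(\underline{f},x)$ for which some $s\in R_\iota$ satisfies $s(x)=0$ and $\eta(\underline{f},s)\neq 0$. It is open, being the image of an open subset of a vector bundle over $I$. The image of $I\smallsetminus I'$ in $A$ is closed, so it is enough to find one tuple outside this image. Take
\[\underline{f}=(\mu_1+x_N^{d_1},\ \mu_2,\ \ldots,\ \mu_c),\]
and let $x=[a_0:\cdots:a_N]$ be a common zero. If $a_0=0$, the first equation gives $a_N=0$. So in all cases $a_N=\lambda a_0$ for some $\lambda\in K$, and the form
\[s=\sigma\,(x_N-\lambda x_0)\]
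vanishes at $x$. Consider a lexicographic order in which $x_1$ is the largest variable and $x_N$ is the second largest. Since $x_1$ divides $\mu_1$, the initial terms of $f_1,\ldots,f_c,s$ are $\mu_1,\ldots,\mu_c,\sigma x_N$. By Lemma \ref{lem:Fedder}(2), we have $(\underline{f},x)\in I'$, as required.

We now verify condition (b). Let $J\subseteq I$ be the open set of pairs for which the differentials of $f_1,\ldots,f_c$ at $x$ are linearly independent. For $(\underline{f},x)\in J$, the forms $s\in R_\iota$ whose restriction to $V(\underline{f})$ is singular at $x$ make up a subspace of codimension $n+1$. These subspaces are the fibres of a vector bundle over $J$. Hence the set $J'\subseteq J$ of pairs for which one such $s$ has $\eta(\underline{f},s)\neq 0$ is open. If $J'$ is nonempty, then it is dense in $I$ and dominates $A$; its fibre over a general $\underline{f}$ is then the open set required in (b).

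It remains to find a point of $J'$. Let $x$ be the coordinate point at which only $x_2$ is nonzero, and work in the chart $x_2=1$. Since $N\geq 3$, the coordinate $x_N$ vanishes at $x$. Let $B\subseteq A$ be the linear subspace defined by
\[\underline{f}(x)=0\quad\text{and}\quad df_1(x)\in K\,dx_N.\]
Each $\mu_i$ vanishes at $x$, and $d\mu_1(x)=0$ because $x_0x_1$ divides $\mu_1$. So $(\mu_1,\ldots,\mu_c)$ lies in $B$, and $\eta(-,\sigma x_N)$ takes the value $1$ there. A general $\underline{f}\in B$ therefore has $\eta(\underline{f},\sigma x_N)\neq 0$. It also has independent differentials at $x$, so $df_1(x)$ is a nonzero multiple of $dx_N$. Thus the restriction of $x_N$ to $V(\underline{f})$ is singular at $x$, and so is that of $\sigma x_N$. We conclude that $(\underline{f},x)\in J'$.
\end{proof}

\begin{cor}\label{cor:CI}
Let $d_1,\ldots,d_c$ and $N$ be as in Theorem \ref{thm:CI}, and let $d\geq 1$. Let $g$ be the geometric genus of a smooth complete intersection of multidegree $(d_1,\ldots,d_c,d)$ in $\PP^N$. Then each $0\leq r\leq g$ is the $p$-rank of such a complete intersection. More precisely, on a general $X$ of multidegree $(d_1,\ldots,d_c)$, the smooth members of $|\cO_X(d)|$ of $p$-rank $r$ form a nonempty set of pure codimension $g-r$.
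\end{cor}

\begin{proof}
A complete intersection $X$ of dimension $n\geq 2$ has $H^{n-1}(X,\cO_X)=0$. Combine Theorems \ref{thm:CI} and \ref{thm:main}.
\end{proof}

\begin{rmk}
The bound on the degrees is nearly optimal for the codimension statement. If $d_1+\cdots+d_c>N+1$, then $\omega_X$ is ample, and the geometric genus
\[h^0(X,\omega_X(d))-h^0(X,\omega_X)\]
of a smooth member of $|\cO_X(d)|$ exceeds $\dim|\cO_X(d)|$ for all large $d$. So a nonempty stratum of $p$-rank zero cannot have the expected codimension. Our argument does not cover the Calabi--Yau case $d_1+\cdots+d_c=N+1$, where splitting sections have no zeros.
\end{rmk}

\end{document}
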